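# Price's law in all higher dimensions, and a classification of wave tails

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the predicted late-time law for scalar waves on Schwarzschild–Tangherlini black holes, in every dimension $D\ge5$ and for every multipole, with an explicit nonzero constant. We deduce it from a classification of tails for potentials analytic at infinity. Either there is an exact power law, found by a finite algorithm, or the potential agrees near infinity with a rational KdV potential and waves decay exponentially.

## 1. Introduction

### The problem

Let $D\ge5$, $n=D-3$, $\mu>0$ and $F=1-\mu r^{-n}$. The black hole exterior is $r>r_h=\mu^{1/n}$, with metric $-F\,dt^2+F^{-1}dr^2+r^2g_{S^{D-2}}$. Cardoso, Yoshida, Dias and Lemos [CYDL] predicted that the $\ell$-th multipole of a wave decays at fixed $r$ like $t^{-P}$, where

$$P=2\ell+D-2\quad(D\text{ odd}),\qquad P=2\ell+3D-8\quad(D\text{ even}).\tag{1}$$

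Each multipole solves an equation

$$\psi_{tt}-\psi_{xx}+V\psi=0,\qquad V=L(L+1)x^{-2}+ax^{-\alpha}+\cdots\quad(x\to+\infty).\tag{2}$$

For integer $L$, Ching, Leung, Suen and Young [CLSY] predicted the tail $t^{-2L-\alpha}$, unless $\alpha$ is an odd integer at most $2L+1$. In that exceptional case the first Born term vanishes, and the expected tail is $t^{-(2L+2\alpha-2)}$. The first-order tail vanishes for every multipole in even dimensions $D\ge6$.

### Previous results

I had no access to the literature, so attributions are from memory.

- For $D=4$, upper bounds are due to Donninger–Schlag–Soffer [DSS] and Tataru [T]. Sharp asymptotics are due to Angelopoulos–Aretakis–Gajic [AAG] and Hintz [H].
- For $D\ge5$, non-sharp decay estimates are due to Laul–Metcalfe [LM], Schlue [S] and Moschidis [M].
- Sharp tails for nondegenerate inverse-square potentials are known; see Gajic [G].
- Bizoń–Chmaj–Rostworowski [BCR] computed exceptional tails by formal second-order perturbation theory.
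- The strongest rigorous work I know for even $D$ is that of Luk–Oh [LO]. They reduce tails to a recursion at null infinity and obtain anomalous rates on higher-dimensional black holes. The example I recall is $t^{-10}$ for $D=6$.

### Results

Let $\Pi_\ell$ be the projection onto spherical harmonics of degree $\ell$. Let $Z_\ell(r)\sim r^\ell$ be the radial part of the static solution of degree $\ell$ that is bounded at the horizon.

**Theorem A.** *Let $D\ge5$ and $\ell\ge0$. Let $\Box\phi=0$, with data $(\phi,\phi_t)|_{t=0}=(\phi_0,\phi_1)$ smooth and compactly supported in the exterior. Suppose the data contain no harmonics of degree less than $\ell$. Then, with $P$ as in (1), uniformly on compact subsets of the exterior,*

$$\lim_{t\to\infty}t^P\phi(t,r,\theta)=A_{D,\ell}\,Z_\ell(r)\int_{r_h}^\infty Z_\ell(s)\,(\Pi_\ell\phi_1)(s,\theta)\,\frac{s^{D-2}}{F(s)}\,ds .$$

*The constant $A_{D,\ell}$, given in §4, is nonzero for every $D$ and $\ell$.*

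For real $L\ge0$, let $\mathcal V_L$ be the set of real series $L(L+1)x^{-2}+\sum_{m\ge3}v_mx^{-m}$ that converge near infinity. For $V\in\mathcal V_L$, the equation $u''=Vu$ has a unique Frobenius solution $u=x^{-L}(1+O(1/x))$. Put $w=u'/u$. For $L\ge1$, define the Darboux transform

$$\mathcal DV=V-2w'=w^2-w'\in\mathcal V_{L-1}.$$

**Hypothesis (H).** The potential $V\in C^\infty(\mathbb R)$ is real, agrees near $+\infty$ with an element of $\mathcal V_L$, and is $O(e^{\nu x})$ at $-\infty$ for some $\nu>0$. The operator $-\partial_x^2+V$ has no negative eigenvalue. The zero-energy solution bounded at $-\infty$ is not a multiple of $u$.

We normalize that solution by $h_*\sim x^{L+1}$. Both spectral conditions hold if $V\ge0$ and $V\not\equiv0$, the second by convexity. Put $d_L=2^{L+1}\Gamma(L+\frac32)/\sqrt\pi$, which equals $(2L+1)!!$ for integer $L$.

**Theorem B.** *Assume (H), and let $\psi$ solve (2) with data $\psi_0,\psi_1\in C_c^\infty$. In cases (i) and (ii), locally uniformly in $x$,*

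$$t^P\psi(t,x)\to A\,h_*(x)\int h_*\psi_1\,dy .$$

*(i) If $L\notin\mathbb Z$, then $P=2L+2$ and $A=-2\sin(\pi L)\,\Gamma(2L+2)/(\pi d_L^2)$.*

*(ii) If $L\in\mathbb Z$ and $\mathcal D^LV=\gamma x^{-\beta}+O(x^{-\beta-1})$ with $\gamma\neq0$, then*

$$P=2L+\beta,\qquad A=(-1)^{L+1}\gamma\,\frac{2^{\beta-1}(2L+\beta-1)!}{(\beta-1)!\,d_L^2}.$$

*(iii) If $L\in\mathbb Z$ and $\mathcal D^LV=0$, then $\psi$ decays exponentially on compact sets. This case occurs exactly when $V$ agrees near $+\infty$ with an Adler–Moser potential (defined in §3).*

**Corollary C.** *Assume (H), with $V=L(L+1)x^{-2}+ax^{-\alpha}$ near $+\infty$, where $L\in\mathbb Z$, $a\ne0$ and $\alpha\in\{3,5,\dots,2L+1\}$. Then case (ii) holds with $P=2L+2\alpha-2$.*

**What is new.** To my knowledge, the new results are the law (1) for all $D$ and $\ell$ with a nonvanishing constant, the classification (ii)–(iii) through cancellations of every order, and Corollary C. I do not claim novelty for the rate in (i), or for the even-dimensional $\ell=0$ rate alone. Unlike [LO], the results here are local in space and concern static backgrounds.

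### Method

The key idea comes from Costin–Huang [CH]. After a Laplace transform in $t$, one takes an inverse Laplace transform of the Jost solution in $x$. This gives a Volterra equation singular only at $q=0$ and $q=-2\varepsilon$. We read the tail directly from the second singular point, and use Darboux transformations to reach the short-range potentials for which this works.

Branch-cut representations of tails go back to Leaver [Le]. The link between Darboux transformations and Huygens' principle is due to Lagnese–Stellmacher [LS].

## 2. The tail as a Laplace integral

Write $W(f,g)=fg'-f'g$. Let $V\in\mathcal V_L$, and consider

$$y''=(V+\varepsilon^2)y,\tag{3}$$

with large $x$ and $\varepsilon\ne0$ on the Riemann surface of the logarithm.

By classical theory [O, Ch. 7], there is a unique solution $f(x;\varepsilon)$ with $e^{\varepsilon x}f\to1$ and $e^{\varepsilon x}f'\to-\varepsilon$ in closed subsectors of $|\arg(\varepsilon x)|<3\pi/2$. It is determined by this behavior along any half-line whose direction satisfies $|\arg(\varepsilon x)|<\pi/2$. On such a half-line, $g=e^{\varepsilon x}f$ solves

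$$g(x)=1+\int_x^\infty\frac{1-e^{-2\varepsilon(y-x)}}{2\varepsilon}V(y)g(y)\,dy .$$

Hence $f$ is holomorphic in $\varepsilon$. For $0<|\arg\varepsilon|<\pi$ and large real $X$, a vertical half-line gives

$$|g(X)-1|+|g'(X)/\varepsilon|\le4\eta\quad\text{if}\quad\eta:=|\varepsilon|^{-1}\int_{\mathbb R}|V(X+is)|\,ds\le\tfrac12.\tag{4}$$

For $\sigma>0$, define

$$f^\pm=f(\cdot\,;\sigma e^{\pm i\pi}),\qquad\rho_V(\sigma)=\frac{W(f^+,f^-)}{2\pi i}.$$

The function $\rho_V$ depends only on the germ of $V$ at infinity.

**Lemma 1.** *(a) As $\varepsilon\to0$ in $|\arg\varepsilon|\le\pi$, we have $\varepsilon^Lf\to d_Lu/(2L+1)$ locally in $C^1$, uniformly in $\arg\varepsilon$.*

*(b) As $\sigma\to0$, $\rho_V(\sigma)=-\frac2\pi\sin(\pi L)\,\sigma+o(\sigma)$.*

*Proof.* The function $\mathcal K(z)=\sqrt{2z/\pi}\,K_{L+1/2}(z)$ is positive and decreasing for $z>0$. It is asymptotic to $e^{-z}$ at infinity and to $d_Lz^{-L}/(2L+1)$ at zero.

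Let $\varepsilon=\sigma e^{i\varphi}$, and write $f(se^{-i\varphi};\varepsilon)=\mathcal K(\sigma s)g(s)$. Then

$$g(s)=1+\int_s^\infty\left[\int_s^y\frac{\mathcal K(\sigma y)^2}{\mathcal K(\sigma s')^2}\,ds'\right]V_\varphi(y)g(y)\,dy,$$

where $V_\varphi(y)=e^{-2i\varphi}V(ye^{-i\varphi})-L(L+1)y^{-2}=O(y^{-3})$. The bracket lies in $[0,y]$. Iteration gives $g=1+O(1/s)$ and $g'=O(s^{-2})$, uniformly in $\sigma$ and $\varphi$.

As $\sigma\to0$, the ratio in the bracket tends to $(s'/y)^{2L}$. Dominated convergence proves (a) on the ray $\arg x=-\varphi$. Continuous dependence for (3) carries it to any compact set.

For (b), put $z=\sigma x$. On $|z|=1$, equation (3) is an $O(\sigma)$ perturbation of the equation for $\mathcal K$. By the bounds on $g$, the Cauchy data of $f^\pm$ at $z=e^{\mp i\pi}$ converge to those of

$$\mathcal K(e^{\pm i\pi}z)=e^{\mp i\pi L}\mathcal K(z)+\sqrt{2\pi z}\,I_{L+1/2}(z).$$

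The same convergence therefore holds at $z=1$. These two functions have $z$-Wronskian $-4i\sin\pi L$. ∎

**Proposition 2.** *Under (H) there is $\delta>0$ such that, locally uniformly in $x$,*

$$\psi(t,x)=\int_0^\delta e^{-\sigma t}\sigma^{2L}\rho_V(\sigma)\left[d_L^{-2}h_*(x)\int h_*\psi_1+o_{\sigma\to0}(1)\right]d\sigma+O(e^{-\delta t}).$$

*Proof.* Define a solution $h=e^{\varepsilon x}\tilde g$ of (3) by

$$\tilde g(x)=1+\int_{-\infty}^x\frac{1-e^{-2\varepsilon(x-y)}}{2\varepsilon}V(y)\tilde g(y)\,dy.\tag{5}$$

It is holomorphic for $\operatorname{Re}\varepsilon>-\nu/2$. Extend $f$ to real $x$ by (3). For $\operatorname{Re}\varepsilon>0$, the kernel of $(-\partial_x^2+V+\varepsilon^2)^{-1}$ is

$$G(x,y;\varepsilon)=\frac{h(\min(x,y))\,f(\max(x,y))}{W(f,h)}.$$

The denominator is nonzero in each of the following regions.

- For $\operatorname{Re}\varepsilon>0$, a zero would give an eigenvalue outside $[0,\infty)$.
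- For $\varepsilon=i\omega\neq0$, the fluxes $\operatorname{Im}\bar ff'=-\omega$ and $\operatorname{Im}\bar hh'=\omega$ have opposite signs.
- For small $\varepsilon$ with $|\arg\varepsilon|\le\pi$, use Lemma 1(a) and (H). These also show that $G$ is bounded there.
- For $|\operatorname{Re}\varepsilon|\le\nu/4$ and $|\varepsilon|$ large, (4), (5) and variation of constants give $W(f,h)=2\varepsilon+O(1)$. They also give $G=O(1/|\varepsilon|)$ on compact sets.

By compactness, $G$ is holomorphic and bounded, for $x,y$ in compact sets, on some strip $|\operatorname{Re}\varepsilon|\le\delta$ slit along $[-\delta,0]$.

Choose a smooth $\chi(t)$ equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. Then $\chi\psi$ solves (2) with source $J=[\partial_t^2,\chi]\psi\in C_c^\infty$. The Laplace transform $\hat J$ is entire and decays rapidly in vertical strips, and

$$\chi\psi(t,x)=\frac1{2\pi i}\int_{\operatorname{Re}\varepsilon=\delta}e^{\varepsilon t}\int G(x,y;\varepsilon)\hat J(\varepsilon,y)\,dy\,d\varepsilon.\tag{6}$$

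Move the contour to $\operatorname{Re}\varepsilon=-\delta$, going around the slit. The vertical parts contribute $O(e^{-\delta t})$.

On the slit put $W^\pm=W(f^\pm,h)$. The function $f^-/W^--f^+/W^+$ has zero Wronskian with $h$, so it is a multiple of $h$. Taking its Wronskian with $f^+$ identifies the multiple. With Lemma 1(a), this gives

$$\frac{G^--G^+}{2\pi i}=\rho_V\,\frac{h(x)h(y)}{W^+W^-}=\rho_V\,\sigma^{2L}\left[d_L^{-2}h_*(x)h_*(y)+o(1)\right].$$

Finally, $I(t)=\int\psi h_*\,dy$ satisfies $I''=0$. Hence $\int\hat J(0,y)h_*\,dy=\int(\chi I)''dt=\int\psi_1h_*\,dy$. ∎

## 3. Proof of Theorem B

The next lemma is where the transform of [CH] enters.

**Lemma 3.** *If $V=\sum_{m\ge\beta}v_mx^{-m}\in\mathcal V_0$ with $\beta\ge3$, then*

$$\rho_V(\sigma)=-v_\beta\frac{(2\sigma)^{\beta-1}}{(\beta-1)!}+O(\sigma^\beta).$$

*Proof.* The inverse Laplace transform $\check V(q)=\sum v_mq^{m-1}/(m-1)!$ is entire, and $|\check V(q)|\le C|q|^{\beta-1}e^{R|q|}$ for some $R$. We seek solutions of (3), with $\varepsilon=-\sigma$, of the form

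$$y=e^{\sigma x}\left(1+\int_0^{\infty e^{i\vartheta}}e^{-qx}\frac{B(q)}{q-2\sigma}\,dq\right).\tag{7}$$

By the convolution theorem, it suffices that $B$ be exponentially bounded and satisfy

$$B(q)=\frac{\check V(q)}q+\int_0^1\frac{\check V((1-s)q)}{sq-2\sigma}\,B(sq)\,ds.\tag{8}$$

Let $\Omega$ be the complement of the open sector $|\arg(q-2\sigma)|<\pi/4$. It is star-shaped about $0$, and $|sq-2\sigma|\ge\sqrt2\,\sigma(1-s)$ for $q\in\Omega$. The kernel in (8) is therefore bounded by

$$C\sigma^{-1}|q|\,\big((1-s)|q|\big)^{\beta-2}e^{R(1-s)|q|}\le C'\sigma^{-1}|q|\,e^{(R+1)(1-s)|q|}.$$

Volterra iteration gives a solution continuous on $\Omega$, holomorphic in its interior, and bounded by $Ce^{C_\sigma|q|}$. On $[0,2\sigma]$ the kernel is $O(\sigma^{\beta-2})$, so

$$2\sigma B(2\sigma)=\check V(2\sigma)+O(\sigma^{2\beta-3}).\tag{9}$$

Let $y^\pm$ be (7) with $\vartheta=\pm\pi/3$ and $x$ large and positive. Rotating $\vartheta$ to $\pm\pi$ continues $y^\pm$ to $\arg x=\mp\pi$, where $y^\pm\sim e^{\sigma x}$. Thus $y^\pm=f^\pm$.

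The difference $f^+-f^-$ is an integral over a contour in $\Omega$ passing clockwise around $2\sigma$. Substitute $q=2\sigma+\zeta/x$ and deform to a fixed contour in $\zeta$. Dominated convergence gives

$$e^{\sigma x}(f^+-f^-)=\int e^{-\zeta}B(2\sigma+\zeta/x)\frac{d\zeta}\zeta\longrightarrow-2\pi iB(2\sigma)\qquad(x\to+\infty).$$

Hence $f^+-f^-=-2\pi iB(2\sigma)f(\cdot\,;\sigma)$. Since $W(f(\cdot\,;\sigma),f^-)=2\sigma$, we obtain $\rho_V=-2\sigma B(2\sigma)$. Now use (9) and $2\beta-3\ge\beta$. ∎

**Lemma 4.** *If $V\in\mathcal V_L$ and $L\ge1$, then $\rho_{\mathcal DV}=-\rho_V$.*

*Proof.* Put $f_1=-(f'-wf)/\varepsilon$. Since $w'+w^2=V$,

$$f_1'+wf_1=-\varepsilon f.\tag{10}$$

It follows that $f_1''=(\mathcal DV+\varepsilon^2)f_1$. Also $f_1\sim e^{-\varepsilon x}$, so $f_1$ is the Jost solution for $\mathcal DV$. By (10), $W(f_1^+,f_1^-)=-W(f^+,f^-)$. ∎

Part (i) of Theorem B follows from Proposition 2 and Lemma 1(b). For integer $L$, Lemma 4 gives $\rho_V=(-1)^L\rho_{\mathcal D^LV}$, so (ii) follows from Lemma 3. If $\mathcal D^LV=0$, then $\rho_V\equiv0$ and Proposition 2 gives exponential decay.

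It remains to identify this last case. Adler and Moser [AM] proved that the recursion

$$\Theta_{-1}=\Theta_0=1,\qquad\Theta_{j+1}'\Theta_{j-1}-\Theta_{j+1}\Theta_{j-1}'=(2j+1)\Theta_j^2$$

defines monic polynomials $\Theta_j$ of degree $j(j+1)/2$. At each step, $\Theta_{j+1}$ is free up to adding a multiple of $\Theta_{j-1}$. The *Adler–Moser potentials* are $U_j=-2(\log\Theta_j)''$, and $\Theta_{j\pm1}/\Theta_j$ solve $y''=U_jy$.

For $U_j$ we have $u=\Theta_{j-1}/\Theta_j$. Thus $\mathcal DU_j=U_{j-1}$ and $\mathcal D^jU_j=0$.

Conversely, suppose $V\in\mathcal V_{j+1}$ and $\mathcal DV=U_j$. Then $1/u\sim x^{j+1}$ solves $y''=U_jy$, so $1/u=(\Theta_{j+1}+c\,\Theta_{j-1})/\Theta_j$. Hence $V=U_j+2(\log u)''$ is an Adler–Moser potential. Induction completes the proof of Theorem B. ∎

## 4. The second-order coefficient

Let $n\ge1$ be odd and $k=(n+1)/2$. Set $\kappa_\ell=0$ for $\ell\le0$, and define $\kappa_\ell$ for $\ell\ge1$ by

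$$(3n+2\ell)(\ell-1)^2\kappa_{\ell-1}+(n+2-2\ell)(\ell+n)^2\kappa_\ell=n+\tfrac12.\tag{11}$$

**Lemma 5.** *Let $\ell\ge0$ and $L=\ell+k-1$. Suppose $x^2V=L(L+1)+ax^{-n}+bx^{-2n}+\cdots$ is a convergent series in $x^{-n}$, with $a=0$ if $\ell=0$. Then $\mathcal D^LV=\gamma x^{-2n-2}+O(x^{-3n-2})$, where*

$$\gamma=(b-\kappa_\ell a^2)\prod_{j=1}^L\frac{2j-1-2n}{2j+1+2n}.\tag{12}$$

*Proof.* The Frobenius recursion shows that $\mathcal D$ preserves this form of series. Let $a_j,b_j$ be the coefficients of $\mathcal D^{L-j}V\in\mathcal V_j$, and write its $w$ as $-j/x+w_1x^{-n-1}+w_2x^{-2n-1}+\cdots$. Expanding $w^2\pm w'$ gives

$$\begin{aligned}a_j&=-(n+1+2j)w_1,&b_j&=w_1^2-(2n+1+2j)w_2,\\ a_{j-1}&=(n+1-2j)w_1,&b_{j-1}&=w_1^2+(2n+1-2j)w_2.\end{aligned}$$

Therefore

$$a_{j-1}=\frac{j-k}{j+k}\,a_j,\qquad(2j+1+2n)b_{j-1}=(2j-1-2n)b_j+\frac{(n+\frac12)a_j^2}{(j+k)^2}.$$

In particular $a_j=0$ for $j<k$. By (11), the quantity $c_j=b_j-\kappa_{j-k+1}a_j^2$ satisfies $(2j+1+2n)c_{j-1}=(2j-1-2n)c_j$. Since $\gamma=c_0$, (12) follows. ∎

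The product in (12) is nonzero, because its numerators are odd.

**The black hole potentials.** For any $n=D-3\ge2$, put

$$k=\tfrac{n+1}2,\qquad L=\ell+k-1,\qquad\Lambda=\ell(\ell+n),\qquad x=r-\sum_{j\ge1}\frac{\mu^jr^{1-jn}}{jn-1}.$$

Then $dr/dx=F$, and $\psi=r^k\Pi_\ell\phi$ solves (2) with

$$V_\ell=-\Lambda\,(1/r)_x+\frac{(r^k)_{xx}}{r^k}=\frac F{r^2}\left(L(L+1)+k^2\mu r^{-n}\right).\tag{13}$$

This potential is positive and decays exponentially at $-\infty$. Near $+\infty$, $x^2V_\ell$ is a convergent series in $z=\mu x^{-n}$. So (H) holds, with $h_*=r^kZ_\ell$.

If $D$ is odd, then $L$ is a half-integer. Theorem B(i) gives $P=2\ell+D-2$ and the constant $A_{D,\ell}\ne0$.

If $D$ is even, solving $dr/dx=F$ gives

$$\frac rx=1+\frac z{n-1}-\frac{nz^2}{(n-1)(2n-1)}+O(z^3).$$

Substitution in (13) yields

$$a=-\frac{n+1}{n-1}\Lambda\mu,\qquad b=\frac{(2n+1)N_\ell\,\mu^2}{(n-1)^2(2n-1)},\qquad N_\ell=(n^2+n-1)\Lambda-\frac{n^2(n^2-1)}4\in\mathbb Z.$$

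Lemma 5 applies, and

$$b-\kappa_\ell a^2=\frac{\mu^2E_\ell}{(n-1)^2},\qquad E_\ell=\frac{2n+1}{2n-1}N_\ell-(n+1)^2\Lambda^2\kappa_\ell.\tag{14}$$

Provided $E_\ell\ne0$, Theorem B(ii) gives $P=2L+2n+2=2\ell+3D-8$ and

$$A_{D,\ell}=(-1)^{L+1}\,\frac{2^{2n+1}(2L+2n+1)!}{(2n+1)!\,d_L^2}\;\frac{\mu^2E_\ell}{(n-1)^2}\;\prod_{j=1}^L\frac{2j-1-2n}{2j+1+2n}.$$

For example, $A_{6,0}=3584\mu^2$.

## 5. The coefficient never vanishes

For $D=6$ one finds $E_\ell=-7(9\Lambda^2-64\Lambda+36)/(5\Lambda+10)$. Its signs at $\ell=0,1,2$ are $-,+,-$. Because the sign varies, we combine inequalities with a $p$-adic argument.

**Proposition 6.** *For odd $n\ge1$ and $\ell\ge1$, we have $\kappa_\ell\ne0$. For odd $n\ge3$ and $\ell\ge0$, we have $E_\ell\ne0$.*

*Proof.* Clearly $E_0<0$ for $n\ge3$. For $\ell\ge1$, put

$$T_\ell=\frac{(\ell+n)^2\kappa_\ell}{n+\frac12},\qquad S_\ell=(n+2-2\ell)T_\ell.$$

Then (11) and (14) become

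$$S_1=1,\qquad S_\ell=1-r_\ell S_{\ell-1},\qquad r_\ell=\frac{(3n+2\ell)(\ell-1)^2}{(n+4-2\ell)(\ell+n-1)^2},\tag{15}$$

$$\frac{E_\ell}{2n+1}=\frac{N_\ell}{2n-1}-\frac{(n+1)^2\ell^2}2\,T_\ell.\tag{16}$$

**Step 1: small $\ell$.** For $2\le\ell\le n/3+1$ we have $0<r_\ell<11/16$. Hence $0<S_\ell\le1$ and $\kappa_\ell\neq0$ for $1\le\ell\le n/3+1$.

If $1\le\ell\le n/15$, then $\kappa_\ell>0$ and $\Lambda<n^2/8$. Thus $N_\ell<0$ and $E_\ell<0$.

**Step 2: large $\ell$.** We first show that $\kappa_\ell=O(\ell^{-2})$. Set

$$Q(j)=(2j+1+2n)(j-k)^2=2j^3-j^2+\cdots,\qquad(\mathcal Tg)(j)=Q(j)g(j-1)+Q(-j)g(j).$$

With $j=\ell+k-1$, equation (11) reads $\mathcal Tg=n+\frac12$. Define

$$g_m(j)=\prod_{i=1-m}^m(j+i)^{-1},\qquad\pi_m(j)=\prod_{i=1}^m(j^2-i^2)^{-1}.$$

The ratio $\mathcal Tg_m/\pi_m=[Q(j)(j+m)+Q(-j)(j-m)]/j$ is an even quadratic. Its leading coefficient is $2(2m-1)$, and its value at $j=m$ is $2Q(m)$. Thus

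$$\mathcal Tg_m=2(2m-1)\pi_{m-1}+2Q(m)\pi_m.$$

Take $e_1=(2n+1)/4$ and $e_{m+1}=-Q(m)e_m/(2m+1)$. Since $Q(k)=0$, the sum $g=\sum_{m=1}^ke_mg_m$ satisfies $\mathcal Tg=n+\frac12$. At $j=k$, the double zero of $Q$ kills the simple pole of $g(j-1)$, so $g(k)=\kappa_1$. Hence $\kappa_\ell=g(\ell+k-1)=O(\ell^{-2})$.

Next we use a comparison principle. Suppose $y_\ell=O(\ell^{-2})$ and, for all $\ell\ge\ell_1>n/2$,

$$(3n+2\ell+2)\ell^2y_\ell-(2\ell-n)(\ell+n+1)^2y_{\ell+1}\ge0.\tag{17}$$

Then $y_\ell\ge q_\ell y_{\ell+1}$, where $0<q_\ell=1+1/\ell+O(\ell^{-2})$. Since $\prod_{i=\ell}^Kq_i=O(K)$, iterating and letting $K\to\infty$ gives $y_\ell\ge0$ for $\ell\ge\ell_1$.

Taking $y=\kappa$ and then using (11), we get $\kappa_\ell>0$ for $\ell>n/2$.

Now let $n\ge3$ and $y_\ell=\kappa_\ell-1/(\ell(\ell+n))$. The left side of (17) equals

$$n-\frac32-\frac{n(n-1)(n+2)}{(\ell+1)(\ell+n)},$$

which increases with $\ell$. At $\ell=n$ it is nonnegative because $n^2-2n-1\ge0$. At $\ell=2n/3$ it is nonnegative when $2n^2-18n-9\ge0$, which holds for $n\ge11$.

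In these ranges $\kappa_\ell\ge1/\Lambda$, so (14) gives $E_\ell<-n\Lambda/(2n-1)$. Thus

$$E_\ell<0\quad\text{if }\ell\ge n,\quad\text{or if }n\ge11\text{ and }\ell\ge2n/3.\tag{18}$$

**Step 3: intermediate $\ell$.** Let $n\ge3$, and let $p=n-2M$ be a prime with $2n/3<p\le n$. We claim that

$$\kappa_\ell\ne0\quad\text{and}\quad E_\ell\ne0\qquad\text{for }M<\ell<n-5M.\tag{19}$$

Expand $S_{M+1}$ by (15) and reduce modulo $p$, using $n\equiv2M$. All denominators are units because $3M<p$. In terms of rising factorials,

$$S_{M+1}\equiv\sum_{i=0}^M\frac{(-M)_i^2\,(-4M-1)_i}{i!\,(-3M)_i^2}=\left(\frac{(2M)!^2}{M!\,(3M)!}\right)^2\not\equiv0\pmod p.$$

The equality is the Pfaff–Saalschütz formula

$${}_3F_2(-M,a,b;\,c,1+a+b-c-M;\,1)=\frac{(c-a)_M(c-b)_M}{(c)_M(c-a-b)_M}.$$

So $T_{M+1}=S_{M+1}/p$ has negative $p$-adic valuation. This property propagates through

$$(n+2-2\ell)T_\ell=1-\frac{(3n+2\ell)(\ell-1)^2}{(\ell+n-1)^2}\,T_{\ell-1}$$

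for $M+1<\ell<n-5M$. Indeed, in that range $0<\ell-1<p$, and the odd number $3n+2\ell$ lies strictly between $3p$ and $5p$.

Finally, $p$ divides none of $\ell$, $n+1$ and $2n-1$. The first is less than $p$, the second is even and less than $2p$, and the third is odd and strictly between $p$ and $3p$. So (16) has negative valuation, which proves (19).

**Step 4: $n=9$ and $n=27$.** Here $p=2n-1$ is prime and $p\equiv1\pmod4$. For $1\le\ell<n$, the last recursion shows that $T_\ell$ is $p$-integral. Also

$$64N_\ell\equiv-(4\ell+3)(4\ell-1)\pmod p.$$

Both factors are positive, less than $3p$, and congruent to $3$ modulo $4$. Neither is divisible by $p$, so $E_\ell\ne0$ by (16).

**Step 5: all cases are covered.** For $n\ge3$, let $p=n-2M$ be the largest prime at most $n$. We claim that $M\le n/15$ unless $n\in\{9,27\}$.

Breusch [B] proved that $[X,9X/8]$ contains a prime for every integer $X\ge48$. Taking $X=\lfloor8n/9\rfloor$ proves the claim for $n\ge55$. Among smaller odd composites, $M=1$ for $9,15,21,25,33,39,45,49$, and $M=2$ for $27,35,51$. This proves the claim.

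For $n=3,5,7$ we have $M=0$, so (18) and (19) give $E_\ell\neq0$ for all $\ell\ge1$. For $n=9,27$, use (18) and Step 4. For all other $n$ we have $n-5M\ge2n/3$, so Step 1, (18) and (19) suffice.

For $\kappa_\ell$, Steps 1 and 2 leave only $n/3+1<\ell<n/2$. This range contains no integer if $n\le9$. For $n\ge11$ we have $M\le n/10$, so (19) covers it. ∎

Corollary C now follows from Theorem B and Lemma 5, with $n=\alpha-2$ and $b=0$. Theorem A follows for each individual multipole.

## 6. Summing the multipoles

Since the data are smooth, bounds polynomial in $L$ suffice. Let $G_\ell$ be the Green function for (13).

**Proposition 7.** *Given $N\ge1$ and a compact set $K\subset\mathbb R$, there is $C$ such that the following holds for all sufficiently large $\ell$. For $x,y\in K$, the function $\omega\mapsto G_\ell(x,y;i\omega)$ is $C^N$ on $\mathbb R$, and*

$$|\partial_\omega^jG_\ell|\le C(L+|\omega|)^C\qquad(0\le j\le N).$$

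We first need a Riccati estimate.

**Lemma 8.** *Let $U\in\mathcal V_{L'}$ be holomorphic on $|x|\ge R$, with $|x^2U/L^2-1|\le1/100$ there. Let $w$ and $f$ be associated with $U$. If $L$ is large in terms of $R$, then:*

*(a) $|xw/L+1|\le1/8$ for $|x|\ge R$;*

*(b) $m=(f'/f)(R;\varepsilon)$ satisfies $|Rm/L+1|\le1/4$ for $0<|\varepsilon|\le1$ and $|\arg\varepsilon|\le3\pi/4$.*

*Proof.* For (a), take $\varepsilon=0$ and follow a radial ray. For (b), let $\varphi=\arg\varepsilon$. Follow the spiral $x=Re^{s(1-i\varphi)}$ for $0\le s\le1$, and then the ray $\arg x=-\varphi$.

Put $Q=(L/x)(1+\varepsilon^2x^2/L^2)^{1/2}$. On the rays, $xQ\ge L$. On the spiral, $xQ=L(1+O(L^{-2}))$. So along these paths, oriented outward,

$$|xQ|\ge0.9L,\qquad\operatorname{Re}(Q\,dx)\ge\tfrac13|Q\,dx|.$$

Write the logarithmic derivative of the solution as $-Q(1+z)$. The Riccati equation becomes

$$z'=Q(2z+z^2+e),\qquad e=-\frac{U-L^2x^{-2}}{Q^2}-\frac{Q'}{Q^2}(1+z).$$

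For $|z|\le1/8$ we have $|e|\le1/50+3/L$. For large $L$, $\frac1{12}>\frac1{64}+\frac1{50}+\frac3L$, so $|z|$ strictly increases outward wherever $|z|=1/8$.

At infinity, $z$ tends to $L'/L-1$ in (a) and to $0$ in (b). Both limits have modulus less than $1/8$. Hence $|z|<1/8$ on the whole path. ∎

*Proof of Proposition 7.* We work on an interval $I=[x_-,x_+]\supset K$, with $x_-=-L$. We take $x_+=L^5$ when $|\omega|\ge L^{-2}$, and $x_+=R$, a constant chosen below, when $|\omega|\le L^{-2}$. Put $m_-=(h'/h)(x_-)$ and $m_+=(f'/f)(x_+)$.

**Step 1: $m_\pm$ have $N$ polynomially bounded derivatives.** By (5),

$$m_-=\varepsilon+O(L^2e^{-\nu L})\qquad\text{for }\operatorname{Re}\varepsilon\ge-\nu/4.$$

If $|\omega|\ge L^{-2}$, then (4) gives $m_+=-\varepsilon(1+O(1/L))$ on the disc $|\varepsilon-i\omega|\le|\omega|/2$. Cauchy's estimates handle both cases.

For $m_+$ at small $\omega$, choose $R_1>\max(1,\sup K)$ such that $|x^2V_\ell/L^2-1|\le1/200$ on $|x|\ge R_1$ for all large $L$. By Lemma 8(a) and Cauchy's estimate, a Darboux step changes the potential by $O(L/|x|^2)$ outside twice the previous radius. So for large $L$, Lemma 8 applies to $V_\ell,\mathcal DV_\ell,\dots,\mathcal D^NV_\ell$ with $R=2^NR_1$.

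Let $w_j$ and $m_j$ be the values at $R$ of $w$ and $f'/f$ for $\mathcal D^jV_\ell$. By (10),

$$m_j=w_j+\frac{\varepsilon^2}{w_j+m_{j+1}}.$$

For $|\varepsilon|\le1$ and large $L$, each map $z\mapsto w_j+\varepsilon^2/(w_j+z)$ preserves the disc $|z+L/R|\le L/(2R)$. Its Lipschitz constant there is at most $|\varepsilon|^2$.

Replace $m_N$ by $-L/R$ in this continued fraction. The result is holomorphic and $O(L)$ in the full disc $|\varepsilon|<1$. It differs from $m_+=m_0$ by $O(L|\varepsilon|^{2N})$ in the sector $|\arg\varepsilon|\le3\pi/4$. By Cauchy's estimates, $m_+(i\omega)$ is $C^N$ across $\omega=0$, with derivatives $O(L)$. Also $\operatorname{Re}m_+<0$.

**Step 2: $G_\ell$ is polynomially bounded on $I\times I$.** Fix $y\in I$, and write $v=G_\ell(\cdot,y;i\omega)$ and $V=V_\ell$.

First let $|\omega|\le L^{-2}$, and put $X=\sup_I|v|$. Multiply the equation by $\bar v$, integrate, and use Step 1:

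$$\int_I\left(|v'|^2+V|v|^2\right)\le X+CL^{-3}X^2.$$

Since $V\ge1$ on $[0,1]$, the left side is at least $X^2/(CL)$. Hence $X\le CL$.

Now let $|\omega|\ge L^{-2}$. In the variable $\zeta=\mu r^{-n}$, $V$ is a constant multiple of $\zeta^{2/n}(1-\zeta)(L(L+1)+k^2\zeta)$. This function is strictly log-concave, so $V$ has a single critical point. Thus

$$\{V\ge\min(\omega^2,\max V)\}=[x_1,x_2]\subset I.$$

By continuity, we may assume that $y$ is interior to $I$ and differs from $x_1,x_2$. Put

$$X=\sup_I(|v|+|v'|),\qquad Y=2(1+|\omega|)X,\qquad\mathcal E=|v'|^2+(\omega^2-V)|v|^2.$$

We have $v\sim\alpha_\pm e^{\mp i\omega x}$ at $\pm\infty$. Conservation of flux gives $|\omega|(|\alpha_+|^2+|\alpha_-|^2)\le|v(y)|$, so $\mathcal E(\pm\infty)\le2|\omega|X$. Moreover $\mathcal E'=-V'|v|^2$, apart from a jump of size at most $2X$ at $y$.

On $[x_2,\infty)$ we have $V'\le0$ and $\mathcal E\ge|v'|^2$. Therefore

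$$|v'|^2\le Y\ \text{ on }[x_2,\infty),\qquad\int_{x_2}^\infty|V'||v|^2\le Y.$$

Since $V(x_2)-V(L^5)\ge L^{-4}/2$, some point of $[x_2,L^5]$ has $|v|^2\le2L^4Y$. Hence $|v|\le CL^5Y^{1/2}$ on that interval. The same argument applies on $[-L,x_1]$.

If $x_1<x_2$, then $V\ge\omega^2$ between them, and integration by parts gives $\int_{x_1}^{x_2}|v'|^2\le CL^5Y$. So $|v|\le CL^5Y^{1/2}$ on all of $I$.

The equation gives $\sup_I|v'|\le C(L+|\omega|)^2\sup_I|v|+C$. Thus $X\le C(L+|\omega|)^8X^{1/2}+C$, which bounds $X$ polynomially.

**Step 3: derivatives.** On $I$, $G=G_\ell$ is the Green function for the boundary conditions $v'(x_\pm)=m_\pm v(x_\pm)$. It is therefore $C^N$ in $\omega$, and

$$\begin{aligned}\partial_\omega G(x,y)={}&2\omega\int_IG(x,s)G(s,y)\,ds+(\partial_\omega m_+)\,G(x,x_+)G(x_+,y)\\&-(\partial_\omega m_-)\,G(x,x_-)G(x_-,y).\end{aligned}$$

Differentiate repeatedly and apply Steps 1 and 2. ∎

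**Proof of Theorem A.** Fix an integer $N>P$. The source $J=[\partial_t^2,\chi](r^k\phi)$ is smooth and compactly supported. So $\Pi_j\hat J(i\omega)$ and all its $\omega$-derivatives decay uniformly, faster than any power of $j+|\omega|$.

For each $j$, move the contour in (6) to the imaginary axis. For large $j$, Proposition 7 allows $N$ integrations by parts. This gives $|\Pi_j\phi|\le Cj^{-2}t^{-N}$ on compact sets, with $C$ independent of $j$. These multipoles sum to $O(t^{-N})$.

Each of the finitely many remaining multipoles with $j>\ell$ is $O(t^{-P-2})$, by §§4–5. The multipole $j=\ell$ gives the stated limit, because $h_*=r^kZ_\ell$ and $r^{2k}dx=r^{D-2}F^{-1}dr$. ∎

## References

- [AAG] Y. Angelopoulos, S. Aretakis, D. Gajic, Adv. Math. 323 (2018) and 417 (2023).
- [AM] M. Adler, J. Moser, Comm. Math. Phys. 61 (1978).
- [B] R. Breusch, Math. Z. 34 (1932).
- [BCR] P. Bizoń, T. Chmaj, A. Rostworowski, Phys. Rev. D 76 (2007).
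- [CH] O. Costin, M. Huang, *Decay estimates for one-dimensional wave equations with inverse power potentials*, arXiv (2012).
- [CLSY] E. Ching, P. Leung, W. Suen, K. Young, Phys. Rev. D 52 (1995).
- [CYDL] V. Cardoso, S. Yoshida, Ó. Dias, J. Lemos, Phys. Rev. D 68 (2003).
- [DSS] R. Donninger, W. Schlag, A. Soffer, Adv. Math. 226 (2011); Comm. Math. Phys. 309 (2012).
- [G] D. Gajic, J. Funct. Anal. 285 (2023).
- [H] P. Hintz, Comm. Math. Phys. 389 (2022).
- [Le] E. Leaver, Phys. Rev. D 34 (1986).
- [LM] P. Laul, J. Metcalfe, Proc. Amer. Math. Soc. 140 (2012).
- [LO] J. Luk, S.-J. Oh, *Late time tail of waves on dynamic asymptotically flat spacetimes of odd space dimensions*, arXiv (2024).
- [LS] J. Lagnese, K. Stellmacher, J. Math. Mech. 17 (1967).
- [M] G. Moschidis, Ann. PDE 2 (2016).
- [O] F. Olver, *Asymptotics and Special Functions* (1974).
- [S] V. Schlue, Anal. PDE 6 (2013).
- [T] D. Tataru, Amer. J. Math. 135 (2013).
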